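\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bE{\mathbb{E}}
\newcommand\bX{\mathbb{X}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\fn{\mathfrak{n}}
\newcommand\dw{\operatorname{dist}_w}

\begin{document}

\title[SPDE\MakeLowercase{s} with space-dependent stable operators]{Maximal $L_p$-regularity for SPDEs with space-dependent stable operators and the Kakeya problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 35B65, 45K05, 42B25, 60G52}
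\keywords{Stochastic partial differential equations, nonlocal equations, maximal $L_p$-regularity, Nikodym maximal function, Dirichlet problem}

\begin{abstract}
We study maximal $L_p$-regularity for parabolic equations and SPDEs whose leading part is a nondegenerate stable operator of order $\alpha\in(0,2)$ that depends on the space variable. The spectral measure may be singular, and it is only measurable in $(\omega,t)$ and weakly continuous in $x$. We find a critical exponent $p_*$. Maximal regularity holds for all such operators when $p>p_*$, and even the $L_p$-bound of the solution can fail when $p<p_*$. We prove that $p_*=1\vee\frac{d}{1+\alpha}$ if $\alpha\geq\frac{d-2}{d+2}$, and that this formula holds for every $\alpha$ if and only if the Kakeya maximal conjecture holds in $\bR^d$. We also solve the Dirichlet problem in weighted Sobolev spaces, where a new restriction on the weight appears.
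\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Sobolev regularity of stochastic partial differential equations (SPDEs) whose leading operator is nonlocal, possibly singular, and dependent on $x$. Our model is
\begin{equation}\label{spde}
\begin{cases}
du=(Lu+f)\,dt+\sum_{k=1}^\infty g^k\,dw^k_t,\quad &(t,x)\in(0,T)\times D,\\
u(0,x)=u_0,&x\in D,\\
u(t,x)=0,&(t,x)\in[0,T]\times D^c,
\end{cases}
\end{equation}
where
\begin{itemize}
\item $d\geq2$, and $D$ is either $\bR^d$ or a bounded $C^{1,\sigma}$ open set with $\sigma\in(0,1)$,
\item $L$ is a nondegenerate symmetric stable operator of order $\alpha\in(0,2)$, measurable in $(\omega,t)$ and weakly continuous in $x$,
\item $w^1,w^2,\dots$ are independent Wiener processes.
\end{itemize}

We begin with the operator. For $e$ in the unit sphere $S$ of $\bR^d$, put
\begin{equation}\label{oper}
\begin{aligned}
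L_eu(x)&:=\int_0^\infty\big(u(x+re)+u(x-re)-2u(x)\big)\frac{dr}{r^{1+\alpha}},\\
Lu(x)&:=\int_S L_eu(x)\,\mu_{t,x}(\omega,de).
\end{aligned}
\end{equation}
The finite measure $\mu_{t,x}$ is the spectral measure of $L$. The uniform measure gives a multiple of $-(-\Delta)^{\alpha/2}$. A basic singular example is the generator of
\begin{equation}\label{sde}
dY_t=A(Y_{t-})\,dZ_t,
\end{equation}
where $Z$ has independent symmetric $\alpha$-stable coordinates. Here $\mu_x$ is carried by the directions of the columns of $A(x)$. These directions turn with $x$, so the measures at two nearby points are in general mutually singular.

When $\mu$ does not depend on $x$, maximal $L_p$-regularity in $\bR^d$ holds for every $p\in(1,\infty)$; see Zhang \cite{Z}. The Dirichlet problem was solved in weighted Sobolev spaces by Dong and Ryu \cite{DR} for deterministic equations, and by Kim and Ryu \cite{KR} for SPDEs. For second-order equations, one passes from such results to continuous coefficients by freezing the coefficients, with no loss in the range of $p$ (cf. \cite{Kr}). We ask what remains of this principle for \eqref{oper}.

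The $L_p$-theories in \cite{Z,MP,DJK,DJK2} treat kernels in which $x$ enters through a H\"older or Dini-type density with respect to one fixed L\'evy measure. The closest earlier work that allows moving directions is that of Bass and Chen \cite{BC}. They proved weak uniqueness for \eqref{sde} with continuous $A$ by means of an $L_p$-estimate for sufficiently large $p$. In the other direction, solutions of \eqref{sde} may have unbounded transition densities even when $A$ is Lipschitz; see \cite{KRS}, and \cite{KKS} for general stable-like processes. To our knowledge, the range of $p$ for which an $L_p$-theory exists has not been identified.

The obstacle is geometric. Suppose that the lines of jumps issued from all points of an open set pass through one point. The process then lands within distance $\delta$ of this point at a rate of order $\delta$, and it stays there for a time of order $\delta^\alpha$. Thus a source $f=1_{B_\delta}$, of norm about $\delta^{d/p}$, produces a solution of size $\delta^{1+\alpha}$. This forces $p\geq d/(1+\alpha)$. Lines may also concentrate in the more intricate ways measured by the Nikodym maximal function. We show that this is the only obstruction.

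Our results are as follows. The exponent $p_*=p_*(d,\alpha)$ is defined in \eqref{pstar}.

\vspace{1mm}
$(1)$ Theorem \ref{thm_max}: A maximal inequality over all directions.

For $p>p_*$ we prove
\[
\big\|\sup_{e\in S}|L_eu|\big\|_{L_p}\leq N\|(-\Delta)^{\alpha/2}u\|_{L_p},
\]
together with H\"older continuity in $e$. On one frequency band this is a standard consequence of bounds for the Nikodym maximal function. The difficulty is to add all bands without losing a power of the eccentricity of the tubes. We do this with a martingale inequality in which the direction is the same at every scale. Martingale methods for maximal multipliers were used in \cite{GHS,De}, and the connection between variable kernels and directional maximal operators goes back at least to \cite{CDR}.

\vspace{1mm}
$(2)$ Theorems \ref{thm_whole} and \ref{thm_dom}: Maximal regularity.

For $p>p_*$ we prove existence, uniqueness and maximal regularity, both in $\bR^d$ and in the weighted spaces of \cite{KR}. No rate of continuity in $x$ is required.

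\vspace{1mm}
$(3)$ Theorem \ref{thm_fail} and Corollary \ref{cor}: Sharpness and the Kakeya problem.

For $1<p<p_*$ we construct an operator with H\"older continuous coefficients for which $\|u\|_{L_p}$ is not controlled by $\|\partial_tu-Lu\|_{L_p}$. For $1<p\leq d/(1+\alpha)$ the coefficients can be taken smooth. In particular, there is no $L_2$-theory when $d\geq2+2\alpha$. By Wolff's theorem \cite{W},
\[
p_*=1\vee\frac d{1+\alpha}\qquad\text{if }\alpha\geq\frac{d-2}{d+2}.
\]
This covers all $\alpha$ in the plane and all $\alpha\geq1$ in every dimension. The same formula for all $\alpha$ is equivalent to the Kakeya maximal conjecture.

\vspace{1mm}
$(4)$ Theorem \ref{thm_mart}: The martingale problem.

We extend the uniqueness theorem of \cite{BC}, for uniformly continuous coefficients, to arbitrary spectral measures. The resulting representation formula is used in the counterexamples.

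\vspace{1mm}
Section \ref{sec_pre} contains the function spaces, the assumptions and the definition of $p_*$. The results are stated in Section \ref{sec_main} and proved in Sections \ref{sec_pmax}--\ref{sec_pfail}. Appendix \ref{app} treats coefficients that do not depend on $x$.

We close with notation. The normalized surface measure on $S$ is $\mu^0$, and $L^0:=\int_SL_e\,\mu^0(de)=-c(-\Delta)^{\alpha/2}$. Norms in $L_q(S)$ are taken with respect to $\mu^0$. The unit point mass at $e$ is $[e]$, and $M$ is the Hardy--Littlewood maximal operator. We write $a\wedge b$ and $a\vee b$ for the minimum and the maximum. Constants $N,c>0$ may change from line to line. We fix a filtered probability space satisfying the usual conditions, with predictable $\sigma$-field $\mathcal P$, and we usually omit $\omega$.

\section{Preliminaries}\label{sec_pre}

\subsection{Function spaces}

We write $H^\gamma_p$ and $B^\gamma_{p,p}$ for the Bessel potential and Besov spaces on $\bR^d$. For a bounded open set $D$, let $\psi$ be a regularized distance to $\partial D$. Let $H^\gamma_{p,\theta}(D)$ and $B^\gamma_{p,p;\theta}(D)$ be the weighted spaces of \cite[Section 2.1]{KR}. It is convenient to re-index them:
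\[
Z^\gamma_{p,b}:=\psi^{\gamma-b}H^\gamma_{p,d}(D),\qquad 1<p<\infty,\ 0\leq\gamma\leq2,\ b\in\bR .
\]
Thus $Z^0_{p,b}$ has the norm $\|\psi^bu\|_{L_p(D)}$, and the norm of $Z^2_{p,b}$ is equivalent to $\sum_{m\leq2}\|\psi^{b-2+m}D^mu\|_{L_p(D)}$.

\begin{lemma}\label{lem_Z}
$(i)$ $C_c^\infty(D)$ is dense in $Z^\gamma_{p,b}$.

$(ii)$ The spaces $Z^\gamma_{p,b}$ form a complex interpolation scale, linearly in $(1/p,\gamma,b)$.

$(iii)$ Multiplication by a function in $C^2_b(\bR^d)$ is bounded in $Z^\gamma_{p,b}$. Extension by zero is bounded from $Z^\gamma_{p,0}$ to $H^\gamma_p$.
\end{lemma}

\begin{proof}
For $(i)$, see \cite[Lemma 2.1]{KR}. By its definition, $Z^\gamma_{p,b}$ is a retract of the space of sequences $(u_n)$ with $(e^{n(d/p+b-\gamma)}\|u_n\|_{H^\gamma_p})_n\in l_p$, and the retraction does not depend on the parameters. This gives $(ii)$. Assertion $(iii)$ is clear for $\gamma=0,2$ and follows by interpolation in general.
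\end{proof}

To treat both settings at once, we put
\[
X^\gamma:=H^\gamma_p,\qquad U:=B^{\alpha-\alpha/p}_{p,p}
\]
if $D=\bR^d$. If $D$ is bounded and $\theta\in\bR$, we put
\begin{equation}\label{def_a}
a:=\frac\alpha2+\frac{\theta-d}p,\qquad X^\gamma:=Z^\gamma_{p,a}=\psi^{\gamma-\alpha/2}H^\gamma_{p,\theta}(D),
\end{equation}
and $U:=\psi^{\alpha/2-\alpha/p}B^{\alpha-\alpha/p}_{p,p;\theta}(D)$. Let $\bX^\gamma:=L_p(\Omega\times(0,T),\mathcal P;X^\gamma)$, and let $\bX^\gamma(l_2)$ be its $l_2$-valued version. Finally, $\cH_p(T)$ is the space of nonrandom functions $u$ with $u(0)=0$ and
\[
\|u\|_{\cH_p(T)}:=\|u\|_{L_p(0,T;X^\alpha)}+\|\partial_tu\|_{L_p(0,T;X^0)}<\infty .
\]

\subsection{Nonlocal operator}

For finite measures $\mu,\mu'$ on $S$, let $\dw(\mu,\mu')$ be the supremum of $\int\varphi\,d(\mu-\mu')$ over all $1$-Lipschitz functions $\varphi$ with $|\varphi|\leq1$. This distance metrizes weak convergence.

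\begin{assumption}\label{ass}
For $\varphi\in C(S)$, the function $\int\varphi\,d\mu_{t,x}$ is $\mathcal P\times\mathcal B(\bR^d)$-measurable. Moreover, the following hold for all $\omega,t,x,y$.

$(i)$ $\mu_{t,x}(S)\leq\Lambda_1$ and $\inf_{\xi\in S}\int_S|\xi\cdot e|^\alpha\mu_{t,x}(de)\geq\Lambda_0>0$.

$(ii)$ $\dw(\mu_{t,x},\mu_{t,y})\leq\varpi(|x-y|)$, where $\varpi$ is nondecreasing and $\varpi(0+)=0$.
\end{assumption}

The generator of \eqref{sde} satisfies this assumption if $A$ is bounded and uniformly continuous, $A^{-1}$ is bounded, and $Z$ is any nondegenerate symmetric $\alpha$-stable process. For the Dirichlet problem we also impose the condition of \cite{DR,KR} at each point.

\begin{assumption}\label{ass_dom}
For each $x$ there is a measure $\mu^{(1)}_x$, independent of $(\omega,t)$, which satisfies Assumption \ref{ass} $(i)$ and is such that $\mu_{t,x}\geq\mu_x^{(1)}$ for all $(\omega,t)$.
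\end{assumption}

Let $\kappa\in(0,1)$, and let $\mu,\mu'$ have mass at most $\Lambda_1$. Mollifying $G$ at the scale $\dw(\mu,\mu')$ gives
\begin{equation}\label{weak}
\Big|\int_SG\,d(\mu-\mu')\Big|\leq N(d,\Lambda_1)\dw(\mu,\mu')^\kappa\|G\|_{C^\kappa(S)}.
\end{equation}

Next we collect the known results for operators independent of $x$. For bounded $D$, set $\beta:=1+\alpha$ if $D$ is convex and $\beta:=\alpha$ otherwise. We call $(p,\theta)$ \emph{admissible} if $p\geq2$ and
\[
\theta\in(d-1,d-1+p)\ \text{ for convex }D,\qquad
\theta\in\Big(d-\frac\alpha2,d-\frac\alpha2+\frac{\alpha p}2\Big)\ \text{ otherwise}.
\]

\begin{lemma}\label{lem_known}
$(i)$ If $D$ is bounded, $1<q<\infty$ and $0<b<\beta-1/q$, then $\|L_eu\|_{Z^0_{q,b}}\leq N\|u\|_{Z^\alpha_{q,b}}$ uniformly in $e$.

$(ii)$ Let $\mu_t$ be nonrandom and independent of $x$, and let Assumption \ref{ass} hold. Suppose either that $D=\bR^d$ and $1<p<\infty$, or that $D$ is bounded, $(p,\theta)$ is admissible and Assumption \ref{ass_dom} holds. Then, for $t\leq T$, the map $\partial_t-L$ is an isomorphism from $\cH_p(t)$ onto $L_p(0,t;X^0)$. The norm of its inverse is at most $N(d,p,\theta,\alpha,\Lambda_0,\Lambda_1,D,T)$.

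$(iii)$ Let $p\geq2$, with $(p,\theta)$ admissible if $D$ is bounded. Then \eqref{spde} with $L=L^0$ has a solution satisfying \eqref{est} below.
\end{lemma}

\begin{proof}
For $(i)$, apply \cite[Lemma 2.8]{KR} (see also \cite[Lemma 4.10]{DR}) to $L^0$ and to $L^0+L_e$. For bounded $D$, $(ii)$ is \cite[Lemma 4.2]{KR} (see also \cite[Theorem 2.7]{DR}), and $(iii)$ is \cite[Theorem 3.4]{KR}. For $D=\bR^d$, $(iii)$ is contained in \cite{NVW}. In this case $(ii)$ is also essentially known \cite{Z}; since we need the stated dependence of the constant, we prove it in Appendix \ref{app}.
\end{proof}

\subsection{The Nikodym maximal function}

For $\delta\in(0,1]$ and $e\in S$, let $T^\delta_e:=\{y:|y\cdot e|\leq1,\ |y-(y\cdot e)e|\leq\delta\}$. Define
\[
\cN_\delta h(x):=\sup_{e\in S}\frac1{|T_e^\delta|}\int_{x+T^\delta_e}|h|\,dy,\qquad
\fn(p):=\limsup_{\delta\to0}\frac{\log\|\cN_\delta\|_{L_p\to L_p}}{\log(1/\delta)} .
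\]
By interpolation, $\fn$ is a convex function of $1/p$. Also $\fn\geq0$ and $\fn(\infty)=0$, so $p\,\fn(p)$ is nonincreasing. The choice $h=1_{B_\delta}$ shows that $\fn(p)\geq d/p-1$. C\'ordoba \cite{C} for $d=2$, and Wolff \cite{W} for $d\geq3$, proved that
\begin{equation}\label{wolff}
\fn(p)=d/p-1,\qquad 1\leq p\leq(d+2)/2.
\end{equation}
The Nikodym maximal conjecture states that $\fn(d)=0$. By a theorem of Tao \cite{T}, it is equivalent to the Kakeya maximal conjecture in $\bR^d$. We define
\begin{equation}\label{pstar}
p_*:=\inf\{p>1:\fn(p)<\alpha\}.
\end{equation}
Since $p\,\fn(p)$ is nonincreasing, we have $\fn(p)<\alpha$ for $p>p_*$ and $\fn(p)>\alpha$ for $1<p<p_*$. For the same reason, \eqref{wolff} gives $\fn(p)\leq(d-2)/(2p)$ for $p\geq(d+2)/2$. Therefore
\begin{equation}\label{pbounds}
1\vee\frac d{1+\alpha}\leq p_*\leq1\vee\frac d{1+\alpha}\vee\frac{d-2}{2\alpha}.
\end{equation}
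The two bounds coincide if $\alpha\geq(d-2)/(d+2)$.

\section{Main results}\label{sec_main}

\subsection{A maximal inequality}

Put
\[
\cM_\kappa u(x):=\|e\mapsto L_eu(x)\|_{C^\kappa(S)}.
\]

\begin{theorem}\label{thm_max}
Let $p_*<p<\infty$ and $0<\kappa<1\wedge(\alpha-\fn(p))$. Then for all $u\in C_c^\infty(\bR^d)$,
\begin{equation}\label{maxineq}
\|\cM_\kappa u\|_{L_p}\leq N(d,p,\alpha,\kappa)\|(-\Delta)^{\alpha/2}u\|_{L_p}.
\end{equation}
\end{theorem}

Hence $u\mapsto L_\cdot u$ extends to a bounded map from $H^\alpha_p$ to $L_p(\bR^d;C^\kappa(S))$, and \eqref{oper} defines $Lu$ for every $u\in H_p^\alpha$. For bounded $D$ the same is done with Lemma \ref{lem_wmax} below.

\subsection{Maximal regularity}

By a solution of \eqref{spde} we mean $u\in\bX^\alpha$ such that, for each $\phi\in C_c^\infty(D)$, almost surely for all $t\leq T$,
\[
(u(t),\phi)=(u_0,\phi)+\int_0^t(Lu+f,\phi)\,ds+\sum_k\int_0^t(g^k,\phi)\,dw^k_s .
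\]

\begin{theorem}\label{thm_whole}
Let $D=\bR^d$, $T<\infty$ and $p_*<p<\infty$, and let Assumption \ref{ass} hold. Then $L:X^\alpha\to X^0$ is bounded uniformly in $(\omega,t)$. Moreover, the following hold with $N=N(d,p,\alpha,\Lambda_0,\Lambda_1,\varpi,T)$.

$(i)$ If $\mu$ is nonrandom and $f\in L_p(0,T;X^0)$, then there is a unique $u\in\cH_p(T)$ with $\partial_tu=Lu+f$. It satisfies $\|u\|_{\cH_p(T)}\leq N\|f\|_{L_p(0,T;X^0)}$.

$(ii)$ Let $p\geq2$, $u_0\in L_p(\Omega,\mathcal F_0;U)$, $f\in\bX^0$ and $g\in\bX^{\alpha/2}(l_2)$. Then \eqref{spde} has a unique solution, and
\begin{equation}\label{est}
\|u\|_{\bX^\alpha}\leq N\big(\|u_0\|_{L_p(\Omega;U)}+\|f\|_{\bX^0}+\|g\|_{\bX^{\alpha/2}(l_2)}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm_dom}
Let $D$ be a bounded $C^{1,\sigma}$ open set, and let Assumptions \ref{ass} and \ref{ass_dom} hold. Suppose that $p>p_*$, that $(p,\theta)$ is admissible, and that
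\begin{equation}\label{theta}
d-\frac{\alpha p}2<\theta<d-\frac{\alpha p}2+\beta(p-p_*).
\end{equation}
Then all assertions of Theorem \ref{thm_whole} hold in the spaces \eqref{def_a}, with $N$ depending also on $\theta$ and $D$.
\end{theorem}

\begin{remark}
Let $D$ be convex and $p_*=d/(1+\alpha)$. The upper bound in \eqref{theta} then reads $\theta<p+\alpha p/2$. For $p<2(d-1)/\alpha$ this is stronger than the condition $\theta<d-1+p$ of \cite{DR,KR}, and the bound cannot be raised.

To see this, take $x_0\in\partial D$ and a ball $B$ whose double $2B$ is compactly contained in $D$. Let $0\leq\phi\in C_c^\infty(2B)$ equal $1$ on $B$, and put
\[
\mu_x:=\mu^0+\phi(x)\Big[\frac{x-x_0}{|x-x_0|}\Big],\qquad u_\rho(y):=\phi\Big(x_0+\frac{y-x_0}\rho\Big).
\]
By convexity, $\psi\approx\rho$ on the support of $u_\rho$. Hence $\|u_\rho\|_{X^\alpha}\leq N\rho^{\theta/p-\alpha/2}$. On the other hand, $Lu_\rho\geq c\rho$ on $B$ for small $\rho$. Thus $L:X^\alpha\to X^0$ is unbounded if $\theta>p+\alpha p/2$.

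We do not claim that the lower bound in \eqref{theta} is optimal, nor the upper bound for nonconvex $D$.
\end{remark}

\subsection{Sharpness}

Let $D=\bR^d$. Theorem \ref{thm_whole} implies in particular that, for nonrandom $\mu$ and $p>p_*$,
\begin{equation}\label{apriori}
\|u\|_{L_p((0,1)\times\bR^d)}\leq N\|\partial_tu-Lu\|_{L_p((0,1)\times\bR^d)}
\end{equation}
for all $u\in C_c^\infty((0,\infty)\times\bR^d)$. Below $p_*$, even this weak estimate is lost.

\begin{theorem}\label{thm_fail}
$(i)$ Let $0\leq\chi\in C_c^\infty(\bR^d\setminus\{0\})$ equal $1$ on a unit ball centered at distance $3$ from the origin. Let $\mu_x:=\mu^0+\chi(x)[x/|x|]$. Then \eqref{apriori} fails whenever $1<p\leq d/(1+\alpha)$.

$(ii)$ Let $1<p<\infty$ and $\fn(p)>\alpha$; this is the case if $1<p<p_*$. Then there is a bounded family $\mu_x\geq\mu^0$, independent of $(\omega,t)$ and H\"older continuous in $x$ in total variation, for which \eqref{apriori} fails.
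\end{theorem}

\begin{corollary}\label{cor}
For each $d\geq2$, the following are equivalent.

$(a)$ The Nikodym (equivalently, the Kakeya) maximal conjecture holds in $\bR^d$.

$(b)$ $p_*=1\vee\frac d{1+\alpha}$ for all $\alpha\in(0,2)$.

$(c)$ For every $\alpha\in(0,2)$ and every nonrandom $\mu$ satisfying Assumption \ref{ass}, estimate \eqref{apriori} holds with $p=d$.
\end{corollary}

\begin{remark}
If $\alpha\geq(d-2)/(d+2)$, the answer is complete: the $L_p$-theory in $\bR^d$ holds for all operators satisfying Assumption \ref{ass} if and only if $p>1\vee\frac d{1+\alpha}$. For smaller $\alpha$ we identify $p_*$ in terms of $\fn$, but we do not compute it beyond \eqref{pbounds}. Any improvement of \eqref{wolff} improves \eqref{pbounds}. If $p_*>d/(1+\alpha)$ for some $\alpha$, our results leave open the single value $p=p_*$.
\end{remark}

\subsection{The martingale problem}

\begin{theorem}\label{thm_mart}
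Let $D=\bR^d$, and let $\mu$ be independent of $(\omega,t)$ and satisfy Assumption \ref{ass}. For every initial law, the martingale problem for $(L,C_c^\infty(\bR^d))$ has a c\`adl\`ag solution $Y$, and its law is unique. Moreover, if $q>p_*\vee(1+d/\alpha)$ and $f\in C_c^\infty(\bR^d)$, then the solution $u\in\cH_q(T)$ of $\partial_tu=Lu+f$ is
\begin{equation}\label{repr}
u(t,x)=\bE_x\int_0^tf(Y_s)\,ds .
\end{equation}
\end{theorem}

\section{Proof of Theorem \ref{thm_max}}\label{sec_pmax}

Let $E_k$ denote averaging over the dyadic cubes of side $2^{-k}$. We write $L_r(L_s)$ for $L_r(\bR^d;L_s(S))$. The first lemma is the tool for adding the scales. Its point is that only the largest single term, and not the sum, has to be estimated with a supremum over the directions.

\begin{lemma}\label{lem_mart}
Let $1\leq r<s<\infty$, and let $k_0<\dots<k_n$ be integers. For $1\leq i\leq n$, let $G_i(x,e)\geq0$ be measurable and constant in $x$ on dyadic cubes of side $2^{-k_i}$. Suppose that $H\in L_r(\bR^d)$ and that, for every $e$,
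\[
\max_iG_i(\cdot,e)+\sum_iE_{k_{i-1}}G_i(\cdot,e)\leq H.
\]
Then $\|\sum_iG_i\|_{L_r(L_s)}\leq N(r,s)\|H\|_{L_r}$.
\end{lemma}

\begin{proof}
Let $z_i\geq0$ be constant on dyadic cubes of side $2^{-k_i}$. Apply Burkholder's square function inequality \cite{B} to $\sum(z_i-E_{k_{i-1}}z_i)$ on each cube of side $2^{-k_0}$. Using $\sum z_i^2\leq\max z_i\cdot\sum z_i$ and Young's inequality, we obtain
\begin{equation}\label{ros}
\Big\|\sum z_i\Big\|_{L_s}\leq N\Big\|\sum E_{k_{i-1}}z_i\Big\|_{L_s}+N\big\|\max z_i\big\|_{L_s}.
\end{equation}
For $\lambda>0$ and fixed $e$, take
\[
z_i:=G_i\,1_{\{G_i\leq\lambda\}}\,1_{\{\sum_{l\leq i}E_{k_{l-1}}G_l\leq\lambda\}}.
\]
The last factor is constant on cubes of side $2^{-k_{i-1}}$. Hence both functions on the right of \eqref{ros} are at most $H\wedge\lambda$. Moreover, $z_i=G_i$ for all $i$ and $e$ on the set $\{H\leq\lambda\}$. We integrate the $s$-th power of \eqref{ros} over $e$ and use Chebyshev's inequality to get
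\[
\Big|\Big\{x:\Big\|\sum G_i(x,\cdot)\Big\|_{L_s(S)}>\lambda\Big\}\Big|\leq|\{H>\lambda\}|+N\lambda^{-s}\int(H\wedge\lambda)^s\,dx .
\]
Now multiply by $\lambda^{r-1}$ and integrate over $\lambda\in(0,\infty)$, using $r<s$.
\end{proof}

We write $h_{(k)}(y):=2^{kd}h(2^ky)$. Let $\Phi(y)=c_d(1+|y|^2)^{-(d+1)/2}$ be the Poisson kernel. For $j\geq0$, put
\[
\Phi^j_e(y):=\Phi(y)+2^{-j}\int_{-2^j}^{2^j}\Phi(y+re)\,dr,\qquad A^j_kh:=\sup_{e\in S}(\Phi^j_e)_{(k)}*|h| .
\]
A Poisson kernel changes by a bounded factor under translations of the order of its scale. This and the semigroup property give
\begin{equation}\label{poisson}
\Phi^j_e(y+z)\leq N\Phi^j_e(y)\quad(|z|\leq\sqrt d),\qquad\Phi_{(-j-1)}*\Phi^j_e\leq N\Phi_{(-j-1)} .
\end{equation}
We also have, for every $\varepsilon>0$,
\begin{equation}\label{single}
\|A^j_kh\|_{L_p}\leq N_\varepsilon2^{j(\fn(p)+\varepsilon)}\|h\|_{L_p},\qquad A^j_kh\leq N2^{j(d-1)}Mh .
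\end{equation}
By scaling, it suffices to check this for $k=0$. The average of $\Phi*|h|$ over a segment of length $2^{j+1}$ is at most $N$ times its average over the surrounding tube of radius $1$. This tube is a translate of $2^jT_e^{2^{-j}}$, and the first bound follows. The second holds because the kernels $\Phi^j_e$ have a common radially decreasing majorant of integral at most $N2^{j(d-1)}$.

Let $\mathcal S_0$ be the set of functions whose Fourier transform belongs to $C_c^\infty(\bR^d\setminus\{0\})$. For $f\in\mathcal S_0$, let $f=\sum_{k\in\bZ}f_k$ be a smooth Littlewood--Paley decomposition, with $\hat f_k$ supported in $\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$. The sum is finite. Set
\[
\mathcal Q^j(x,e):=\Big(\sum_k\big((\Phi^j_e)_{(k)}*|f_k|\big)^2(x)\Big)^{1/2}.
\]

\begin{lemma}\label{lem_sq}
If $1<p<q<\infty$ and $\varepsilon>0$, then
\[
\|\mathcal Q^j\|_{L_p(L_q)}\leq N(d,p,q,\varepsilon)\,2^{j(\fn(p)+\varepsilon)}\|f\|_{L_p}.
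\]
\end{lemma}

\begin{proof}
\textbf{Case 1.} Let $p<2$. Consider the sublinear map $(h_k)\mapsto(A^j_kh_k)$. By \eqref{single} and \eqref{wolff}, its norm on $L_2(l_2)$ is at most $N2^{j(d/2-1+\varepsilon)}$. By \eqref{single} and the Fefferman--Stein inequality \cite{FS}, its norm on $L_{p_1}(l_2)$ is at most $N2^{j(d-1)}$ for every $p_1\in(1,p)$. We linearize the suprema and interpolate, with $p_1$ close to $1$. This gives the bound $N2^{j(d/p-1+2\varepsilon)}$ on $L_p(l_2)$. Since $d/p-1=\fn(p)$, the Littlewood--Paley inequality finishes this case.

\textbf{Case 2.} Let $p\geq2$ and $r:=p/2$. Let $G_k(x,e)$ be the supremum of $((\Phi^j_e)_{(k)}*|f_k|)^2$ over the dyadic cube of side $2^{-k}$ containing $x$. By \eqref{poisson} and the Cauchy--Schwarz inequality,
\[
G_k\leq N(A^j_kf_k)^2,\qquad G_k\leq N(\Phi^j_e)_{(k)}*|f_k|^2 .
\]
For $h\geq0$ we have $E_mh\leq N\Phi_{(m)}*h$. Hence, by \eqref{poisson} again,
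\[
E_{k-j-1}G_k(\cdot,e)\leq N\Phi_{(k-j-1)}*|f_k|^2 .
\]
The right-hand side does not depend on $e$. Thus Lemma \ref{lem_mart}, with $s=q/2$, applies to each residue class of $k$ modulo $j+1$, with $H=N(H_1+H_2)$ and
\[
H_1:=\sup_k(A^j_kf_k)^2,\qquad H_2:=\sum_k\Phi_{(k-j-1)}*|f_k|^2 .
\]
Since $p\geq2$, we have $\sum_k\|f_k\|_{L_p}^p\leq N\|f\|^p_{L_p}$. So \eqref{single} gives
\[
\|H_1\|^r_{L_r}\leq\sum_k\|A^j_kf_k\|^p_{L_p}\leq N2^{jp(\fn(p)+\varepsilon)}\|f\|_{L_p}^p .
\]
For $w\geq0$ we have $\int H_2w\leq N\int\sum_k|f_k|^2Mw$. By duality and the Littlewood--Paley inequality, $\|H_2\|_{L_r}\leq N\|f\|_{L_p}^2$. Adding the $j+1$ classes, we obtain
\[
\|\mathcal Q^j\|^2_{L_p(L_q)}\leq N(j+1)2^{2j(\fn(p)+\varepsilon)}\|f\|_{L_p}^2.
\]
As $\varepsilon$ is arbitrary, this suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_max}]
The Littlewood--Paley truncations of a test function converge to it in $H^\alpha_p$ and in $C^2_b$. By Fatou's lemma we may therefore assume that $u\in\mathcal S_0$. Put $f:=(-\Delta)^{\alpha/2}u$, and fix $\varphi\in\mathcal S_0$ with $\hat\varphi(\xi)=|\xi|^{-\alpha}$ for $1/2\leq|\xi|\leq2$. Then $u=\sum_k2^{-k\alpha}\varphi_{(k)}*f_k$. By homogeneity,
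\[
L_eu=\sum_k(L_e\varphi)_{(k)}*f_k=\sum_{j\geq0}V^j(\cdot,e),\qquad V^j(\cdot,e):=\sum_k(K^j_e)_{(k)}*f_k .
\]
Here $I_0:=(0,1]$, $I_j:=(2^{j-1},2^j]$ for $j\geq1$, and
\[
K^j_e(y):=\int_{I_j}\big(\varphi(y+re)+\varphi(y-re)-2\varphi(y)\big)\frac{dr}{r^{1+\alpha}} .
\]
Since $\varphi$ is a Schwartz function,
\begin{equation}\label{kern}
|K^j_e|+2^{-j}|\nabla_eK^j_e|\leq N2^{-j\alpha}\Phi^j_e .
\end{equation}
For $j=0$ one uses Taylor's formula here.

Choose $q>p$ and $\varepsilon>0$ so that
\[
\kappa+\frac{d-1}q<1,\qquad\kappa+\frac{d-1}q+\fn(p)+\varepsilon<\alpha .
\]
Morrey's inequality on spherical caps of radius $2^{-j}$ gives
\begin{equation}\label{morrey}
\|G\|_{C^\kappa(S)}\leq N2^{j(\kappa+(d-1)/q)}\big(\|G\|_{L_q(S)}+2^{-j}\|\nabla G\|_{L_q(S)}\big).
\end{equation}
We also use the Littlewood--Paley inequality in $L_p(L_q)$: if $h_k(\cdot,e)$ has frequencies in $\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$, then
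\[
\Big\|\sum_kh_k\Big\|_{L_p(L_q)}\leq N\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_{L_p(L_q)} .
\]
For $p=q$ this is the scalar inequality, and the general case follows from vector-valued Calder\'on--Zygmund theory \cite{BCP}. We apply it to $V^j$ and to $2^{-j}\nabla_eV^j$. By \eqref{morrey}, \eqref{kern} and Lemma \ref{lem_sq},
\begin{align*}
\|V^j\|_{L_p(\bR^d;C^\kappa(S))}&\leq N2^{j(\kappa+(d-1)/q-\alpha)}\|\mathcal Q^j\|_{L_p(L_q)}\\
&\leq N2^{j(\kappa+(d-1)/q+\fn(p)+\varepsilon-\alpha)}\|f\|_{L_p}.
\end{align*}
The exponent is negative, and summation over $j$ proves \eqref{maxineq}.
\end{proof}

\section{Proofs of Theorems \ref{thm_whole} and \ref{thm_dom}}\label{sec_preg}

\subsection{The maximal inequality with weights}

In terms of \eqref{def_a}, condition \eqref{theta} says that $0<a<\beta(1-p_*/p)$. The next proof interpolates between Theorem \ref{thm_max} and an estimate for large exponents. The latter is obtained from H\"older continuity in the direction, as in \cite{BC}.

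\begin{lemma}\label{lem_wmax}
Let $D$ be bounded, $p>p_*$ and $0<a<\beta(1-p_*/p)$. Then there is $\kappa>0$ such that
\[
\|\cM_\kappa u\|_{Z^0_{p,a}}\leq N\|u\|_{Z^\alpha_{p,a}},\qquad u\in C_c^\infty(D).
\]
\end{lemma}

\begin{proof}
Choose $p_0\in(p_*,p)$ and $b$ such that $\bar a:=a/(1-p_0/p)<b<\beta$. Put $\kappa_1:=\frac\alpha4(1-\bar a/b)$. Take $q>p$ so large that
\[
b<\beta-1/q,\qquad\fn(q)\leq\alpha/2,\qquad(d-1)/q<\kappa_1/4 .
\]
Define $s$ by $1/p=(1-s)/p_0+s/q$. Then $s\geq1-p_0/p$, so $a_1:=a/s\leq\bar a$.

By Theorem \ref{thm_max} and Lemma \ref{lem_Z} $(iii)$, the operator $L_e-L_{e'}$ maps $Z^\alpha_{q,0}$ to $Z^0_{q,0}$ with norm at most $N|e-e'|^{\alpha/4}$. By Lemma \ref{lem_known} $(i)$, it maps $Z^\alpha_{q,b}$ to $Z^0_{q,b}$ with norm at most $N$. Interpolating, and using Lemma \ref{lem_known} $(i)$ once more, we get
\[
\|L_eu\|_{Z^0_{q,a_1}}+|e-e'|^{-\kappa_1}\|L_eu-L_{e'}u\|_{Z^0_{q,a_1}}\leq N\|u\|_{Z^\alpha_{q,a_1}} .
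\]
Fubini's theorem and the embedding $W_q^{\kappa_1/2}(S)\subset C^{\kappa_1/4}(S)$ now show that
\[
\|\cM_\kappa u\|_{Z^0_{q,a_1}}\leq N\|u\|_{Z^\alpha_{q,a_1}},\qquad\kappa\leq\kappa_1/4.
\]
For small $\kappa$, Theorem \ref{thm_max} gives the same inequality with $(p_0,0)$ in place of $(q,a_1)$. Both are bounds for the linear map $u\mapsto L_\cdot u$ into a weighted $C^\kappa(S)$-valued Lebesgue space. Complex interpolation with parameter $s$ yields the claim.
\end{proof}

Under the hypotheses of either theorem, we thus have $\kappa>0$ with
\begin{equation}\label{Mbound}
\|\cM_\kappa u\|_{X^0}\leq N\|u\|_{X^\alpha}.
\end{equation}
Since $|Lu|\leq\Lambda_1\cM_\kappa u$, the boundedness of $L$ follows.

\subsection{Commutators}

For $\zeta\in C_c^\infty(\bR^d)$ and $z\in\bR^d$, put $\zeta_z:=\zeta(\cdot-z)$ and
\[
C_{e,z}u:=L_e(\zeta_zu)-\zeta_zL_eu .
\]

\begin{lemma}\label{lem_comm}
Under the hypotheses of either theorem, there is $\gamma<\alpha$ such that
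\[
\sup_{e\in S}\int_{\bR^d}\|C_{e,z}u\|^p_{X^0}\,dz\leq N(\zeta)\|u\|^p_{X^\gamma}.
\]
\end{lemma}

\begin{proof}
We have
\[
C_{e,z}u(x)=u(x)L_e\zeta_z(x)+\int_\bR\big(\zeta_z(x+re)-\zeta_z(x)\big)\big(u(x+re)-u(x)\big)\frac{dr}{|r|^{1+\alpha}} .
\]
Moreover,
\[
\|u(\cdot+re)-u\|_{L_p}\leq N(1\wedge|r|)^{\alpha/2}\|u\|_{H_p^{\alpha/2}},\qquad\|\zeta(\cdot+re)-\zeta\|_{L_p\cap L_\infty}\leq N(1\wedge|r|).
\]
Since $1+\alpha/2>\alpha$, Minkowski's inequality in $L_p(dx\,dz)$ proves the lemma for $D=\bR^d$, with $\gamma=\alpha/2$. It also shows that $C_{e,z}:H^{\alpha/2}_p\to L_p$ is bounded uniformly in $e$ and $z$.

Now let $D$ be bounded. By the last bound and Lemma \ref{lem_Z} $(iii)$, $C_{e,z}$ maps $Z^{\alpha/2}_{p,0}$ to $Z^0_{p,0}$. Take $a'$ with $a<a'<\beta(1-p_*/p)$. By Lemmas \ref{lem_wmax} and \ref{lem_Z} $(iii)$, $C_{e,z}$ maps $Z^\alpha_{p,a'}$ to $Z^0_{p,a'}$. Interpolation with parameter $a/a'$ shows that it maps $X^\gamma$ to $X^0$, where $\gamma=\frac\alpha2(1+a/a')<\alpha$. All these bounds are uniform in $e$ and $z$. Finally, $C_{e,z}u=0$ in $D$ for $z$ outside a bounded set.
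\end{proof}

\subsection{Completion of the proofs}

\textbf{Step 1.} Fix $\omega$. We show that
\begin{equation}\label{ap}
\|u\|_{\cH_p(T)}\leq N\|f\|_{L_p(0,T;X^0)},\qquad f:=\partial_tu-Lu,
\end{equation}
for every $u\in\cH_p(T)$. For $t\leq T$, write $\|\cdot\|_\gamma$ for the norm in $L_p(0,t;X^\gamma)$.

Let $\rho>0$, and take $\zeta\in C_c^\infty(B_\rho)$ with $\|\zeta\|_{L_p}=1$. Then $\int\|\zeta_zh\|_0^p\,dz=\|h\|_0^p$. Below, $N$ is independent of $\rho$, while $N_\rho$ may depend on it. By Lemma \ref{lem_known} $(ii)$ for $L^0$, \eqref{Mbound} and Lemma \ref{lem_comm},
\begin{equation}\label{loc}
\begin{aligned}
\|u\|^p_{\cH_p(t)}&\leq N\int\|\zeta_z(\partial_t-L^0)u\|_0^p\,dz\\
&\leq N\int\|\zeta_zu\|^p_{\cH_p(t)}\,dz+N_\rho\|u\|^p_\gamma .
\end{aligned}
\end{equation}

We freeze the point and also discretize the directions. Choose a Borel map $\pi$ of $S$ onto a finite set $\{e_1,\dots,e_m\}$ such that $|\pi(e)-e|\leq\rho$. Let $L^z$ be the $x$-independent operator whose spectral measure at time $t$ is the image $\bar\mu_{t,z}$ of $\mu_{t,z}$ under $\pi$. For small $\rho$, it satisfies Assumption \ref{ass} with $\Lambda_0/2$ in place of $\Lambda_0$. It also inherits Assumption \ref{ass_dom} when that is imposed. By \eqref{weak},
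\[
|Lu-L^zu|\leq N(\varpi(\rho)+\rho)^\kappa\cM_\kappa u\quad\text{in }B_\rho(z).
\]
We have
\[
(\partial_t-L^z)(\zeta_zu)=\zeta_zf+\zeta_z(Lu-L^zu)-\int_SC_{e,z}u\,\bar\mu_{t,z}(de),
\]
and the last term is bounded by $\Lambda_1\sum_i|C_{e_i,z}u|$. Apply Lemma \ref{lem_known} $(ii)$ to $L^z$ and integrate over $z$. With \eqref{loc}, \eqref{Mbound} and Lemma \ref{lem_comm}, this gives
\[
\|u\|^p_{\cH_p(t)}\leq N\|f\|^p_0+N(\varpi(\rho)+\rho)^{\kappa p}\|u\|^p_\alpha+N_\rho\|u\|_\gamma^p .
\]
Fix $\rho$ so small that the second term on the right can be absorbed. Then use the interpolation inequality $\|u\|_\gamma\leq\varepsilon\|u\|_\alpha+N_\varepsilon\|u\|_0$. Since $\|u(s)\|^p_{X^0}\leq T^{p-1}\|u\|^p_{\cH_p(s)}$, we arrive at
\[
\|u\|^p_{\cH_p(t)}\leq N\|f\|_0^p+N\int_0^t\|u\|^p_{\cH_p(s)}\,ds .
\]
Gronwall's lemma proves \eqref{ap}.

\textbf{Step 2.} The operators $\vartheta L+(1-\vartheta)L^0$, $\vartheta\in[0,1]$, satisfy our assumptions with common constants. Hence \eqref{ap}, Lemma \ref{lem_known} $(ii)$ and the method of continuity prove assertion $(i)$.

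For random $\mu$, we run the same argument in the space of predictable elements of $L_p(\Omega;\cH_p(T))$. It shows that $\partial_t-L$ is an isomorphism from this space onto $\bX^0$.

\textbf{Step 3.} Let $v$ be the solution of \eqref{spde} with $L^0$ in place of $L$, given by Lemma \ref{lem_known} $(iii)$. By \eqref{Mbound}, $\|(L-L^0)v\|_{\bX^0}\leq N\|v\|_{\bX^\alpha}$. Step 2 provides a predictable $w\in L_p(\Omega;\cH_p(T))$ with $\partial_tw=Lw+(L-L^0)v$. Then $u:=v+w$ solves \eqref{spde} and satisfies \eqref{est}. The difference of two solutions belongs almost surely to $\cH_p(T)$ and solves the homogeneous equation. It vanishes by \eqref{ap}. \qed

\section{Proofs of Theorems \ref{thm_mart} and \ref{thm_fail}}\label{sec_pfail}

In this section $D=\bR^d$, and $\mu$ is independent of $(\omega,t)$.

\begin{proof}[Proof of Theorem \ref{thm_mart}]
The operator $L$ maps $C_c^\infty$ into $C_0(\bR^d)$ and satisfies the positive maximum principle. Also $|L(\phi(\cdot/R))|\leq NR^{-\alpha}$ for $\phi\in C_c^\infty$. Hence a nonexplosive solution exists for every initial law; see \cite[Theorem 4.5.4]{EK}.

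Let $Y$ be any solution, and let $m_t$ be the law of $Y_t$. Fix $q>p_*\vee(1+d/\alpha)$ and a bounded continuous $f\in L_q((0,T)\times\bR^d)$. By Theorem \ref{thm_whole} and time reversal, there is $v$ such that
\[
\partial_tv+Lv=-f,\qquad v(T)=0,\qquad\|\cM_\kappa v\|_{L_q}\leq N\|f\|_{L_q}.
\]
The heat kernel of $L^0$ belongs to $L_{q'}((0,T)\times\bR^d)$, where $q'=q/(q-1)$. Hence $v$ is continuous and $|v|\leq N\|f\|_{L_q}$.

Let a superscript $\varepsilon$ denote convolution in $x$ with an even nonnegative mollifier supported in $B_\varepsilon$. Since $L_e$ commutes with convolution, \eqref{weak} gives
\[
|\partial_tv^\varepsilon+Lv^\varepsilon+f^\varepsilon|\leq N\varpi(\varepsilon)^\kappa(\cM_\kappa v)^\varepsilon .
\]
The function $v^\varepsilon$ is absolutely continuous in $t$ with values in $C_b^2$, so Dynkin's formula applies to it. We obtain
\begin{equation}\label{dynkin}
\Big|\int_0^T(f(t),m^\varepsilon_t)\,dt-(v^\varepsilon(0),m_0)\Big|\leq N\varpi(\varepsilon)^\kappa\|f\|_{L_q}\|m^\varepsilon\|_{L_{q'}} .
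\end{equation}
Taking the supremum over $\|f\|_{L_q}\leq1$ gives
\[
\|m^\varepsilon\|_{L_{q'}}\leq N+N\varpi(\varepsilon)^\kappa\|m^\varepsilon\|_{L_{q'}}.
\]
The left-hand side is finite, so it stays bounded as $\varepsilon\to0$. Letting $\varepsilon\to0$ in \eqref{dynkin}, we find
\[
\bE\int_0^Tf(t,Y_t)\,dt=(v(0),m_0).
\]
This proves \eqref{repr}. It also shows that $m_0$ determines every $m_t$. Uniqueness follows from \cite[Theorem 4.4.2]{EK}.
\end{proof}

Fix $\phi\in C_c^\infty(B_5)$ with $1_{B_4}\leq\phi\leq1$. Put $\phi_\rho:=\rho^{-d}\phi(\cdot/\rho)$ and $\tilde\phi_\rho:=\rho^{-d}\phi(\cdot/2\rho)$. The next lemma turns \eqref{apriori} into a statement about integrals along lines.

\begin{lemma}\label{lem_lines}
Let $\mu$ satisfy Assumption \ref{ass}, with $\mu_x=\mu^0$ outside a bounded set. Suppose that \eqref{apriori} holds for some $p\in(1,\infty)$, and let $B$ be a unit ball. Then there is $N$ with the following property. Given finitely many $\rho_i\in(0,1]$ and compactly supported finite measures $h_i\geq0$, put
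\[
F:=\sum_i\rho_i^\alpha\,h_i*\phi_{\rho_i},\qquad G:=\sum_ih_i*\tilde\phi_{\rho_i}.
\]
Then
\begin{equation}\label{lines}
\lambda:=\inf_{x\in B}\int_S\int_{-10}^{10}F(x+re)\,dr\,\mu_x(de)\leq N\|G\|_{L_p}.
\end{equation}
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{bump}
L_eF(x)\geq c\int_{-10}^{10}F(x+re)\,dr-NG(x).
\end{equation}
By superposition, it suffices to consider $F=\rho^\alpha\phi_\rho$ and $G=\tilde\phi_\rho$. If $|x|\geq5\rho$, then $F(x)=0$ and $L_eF(x)=\int_\bR F(x+re)|r|^{-1-\alpha}dr$. If $|x|<5\rho$, then $G(x)=\rho^{-d}$, while $|L_eF(x)|$ and the integral in \eqref{bump} are at most $N\rho^{-d}$. This proves \eqref{bump}. Consequently, $LF\geq c\lambda1_B-NG$.

Take $\chi_0\in C_c^\infty(B)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on the concentric ball $\frac12B$. Then $L\chi_0\geq-N1_B$. Put
\[
w(t,x):=tF(x)+c_1\lambda t^2\chi_0(x).
\]
Since $F\leq G$, for $t\leq1$ and small $c_1>0$ we have
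\[
\partial_tw-Lw\leq NG+\lambda t\big(2c_1+Nc_1-c\big)1_B\leq NG .
\]
Take $q>p\vee p_*\vee(1+d/\alpha)$, and let $u\in\cH_q(1)$ solve $\partial_tu=Lu+G$. Dynkin's formula for $w$, together with \eqref{repr}, gives $w\leq Nu$. Hence $\lambda\leq N\|u\|_{L_p((0,1)\times\bR^d)}$.

It remains to see that \eqref{apriori} applies to $u$. The function $(L-L^0)u$ belongs to $L_q$ and has bounded support, so it belongs to $L_p$. By Duhamel's formula for $L^0$ and Lemma \ref{lem_known} $(ii)$, we get $u\in\cH_p(1)\cap\cH_q(1)$. Shifting in time, mollifying and cutting off, we approximate $u$ in both spaces by functions $u_n\in C_c^\infty((0,\infty)\times\bR^d)$. Then $(\partial_t-L^0)u_n$ converges in $L_p$. Also $(L-L^0)u_n$ converges in $L_q$ with supports in a fixed ball, and therefore in $L_p$. Thus \eqref{apriori} gives $\|u\|_{L_p}\leq N\|G\|_{L_p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fail}]
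$(i)$ The mechanism is the focusing of lines that also produces unbounded transition densities (cf. \cite{KRS}). Let $B$ be the unit ball on which $\chi=1$. For $1\leq i\leq n$, take $\rho_i=2^{-i}$, and let $h_i$ be the point mass at the origin of weight $\rho_i^{d-1-\alpha}$. Then $F=\sum_i\rho_i^{-1}\phi(\cdot/\rho_i)$. For $x\in B$, the line through $x$ in the direction $x/|x|$ passes through the origin. Hence $\lambda\geq8n$. On the other hand,
\[
G(x)\leq N(|x|+2^{-n})^{-1-\alpha}1_{B_5}(x).
\]
So $\|G\|_{L_p}\leq Nn^{1/p}$ when $(1+\alpha)p\leq d$. As $p>1$, this contradicts \eqref{lines} for large $n$.

$(ii)$ Fix $\eta\in(0,1)$ with $\alpha+3\eta<\fn(p)$. There is a sequence $\delta_n$, with $\delta_{n+1}\leq\delta_n/2$ and $\delta_1$ as small as we like, such that
\[
\|\cN_{\delta_n}\|_{L_p\to L_p}\geq\delta_n^{-\alpha-3\eta}.
\]

\textbf{Step 1.} Let $\delta=\delta_n$, and let $\{x_l\}$ be a maximal $\delta$-separated subset of $B_1$. We construct a compactly supported $h\geq0$ such that
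\begin{equation}\label{nik}
\|h\|_{L_p}\leq\delta^{\alpha+2\eta},\qquad\cN_\delta h(x_l)>1\quad\text{for all }l .
\end{equation}
The operator $\cN_\delta$ only involves points at distance at most $2$. So there is $h_0\geq0$, supported in $[0,1]^d$, with $\|h_0\|_{L_p}=1$ and $\|\cN_\delta h_0\|_{L_p}\geq c\delta^{-\alpha-3\eta}$. The function $\cN_\delta h_0$ is supported in a fixed ball $B_R$ and is bounded by $N\delta^{1-d}$. By dyadic pigeonholing, there is $\tau\geq1$ such that $E:=\{\cN_\delta h_0>\tau\}$ satisfies
\[
\tau^p|E|\geq c\,\delta^{-(\alpha+3\eta)p}/\log(1/\delta).
\]

We now use the classical device of random translations \cite{S}. Choose $z_1,\dots,z_m$ independently and uniformly in $B_{R+1}$, where $m=\lceil N\log(1/\delta)/|E|\rceil$. A given point $x_l$ lies in none of the sets $E+z_i$ with probability at most $e^{-cm|E|}$. There are at most $N\delta^{-d}$ such points. Hence, if the constant in the definition of $m$ is large, some choice of the $z_i$ covers all of them. Put $h:=\tau^{-1}\max_ih_0(\cdot-z_i)$. Then $\cN_\delta h(x_l)>1$ for all $l$, and
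\[
\|h\|^p_{L_p}\leq m\tau^{-p}\leq N\log^2(1/\delta)\,\delta^{(\alpha+3\eta)p}.
\]
This gives \eqref{nik}, since $\delta$ is small.

\textbf{Step 2.} For each $l$, choose $e_l$ such that the average of $h$ over $x_l+T^\delta_{e_l}$ exceeds $1$. Put
\[
\nu^n_x:=\sum_l\phi\Big(\frac{5(x-x_l)}{2\delta}\Big)[e_l].
\]
The $l$-th coefficient vanishes outside $B_{2\delta}(x_l)$ and equals $1$ on $B_\delta(x_l)$. Therefore $\nu^n_x(S)\leq N$ everywhere and $\nu^n_x(S)\geq1$ on $B_1$. Moreover, $x\mapsto\nu^n_x$ is Lipschitz in total variation with constant $N/\delta_n$. Define
\[
\mu_x:=\mu^0+\sum_n\delta_n^\eta\,\nu^n_x .
\]
This family is bounded and equals $\mu^0$ outside $B_2$. In total variation,
\[
\|\mu_x-\mu_y\|\leq N\sum_n\delta_n^\eta\big(1\wedge|x-y|/\delta_n\big)\leq N|x-y|^\eta .
\]

\textbf{Step 3.} Suppose that \eqref{apriori} holds for this $\mu$. For $\delta=\delta_n$, apply Lemma \ref{lem_lines} with $B=B_1$, $F=\delta^\alpha h*\phi_\delta$ and $G=h*\tilde\phi_\delta$. If $|x-x_l|\leq2\delta$, then
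\begin{align*}
\int_{-10}^{10}F(x+re_l)\,dr&\geq\delta^{\alpha-d}\int_{-2}^2\int_{B_{2\delta}(x_l+re_l)}h\,dy\,dr\\
&\geq\delta^{\alpha-d+1}\int_{x_l+T^\delta_{e_l}}h\,dy\geq c\delta^\alpha .
\end{align*}
Since $\mu_x\geq\delta^\eta\nu^n_x$, it follows that $\lambda\geq c\delta^{\alpha+\eta}$. But $\|G\|_{L_p}\leq N\delta^{\alpha+2\eta}$ by \eqref{nik}. This contradicts \eqref{lines} as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\fn(d)=0$, then convexity, $\fn(1)=d-1$ and the lower bound on $\fn$ give $\fn(p)=(d/p-1)\vee0$ for all $p$. So $(a)$ implies $(b)$. Under $(b)$ we have $d>p_*$, and $(c)$ follows from Theorem \ref{thm_whole}. Finally, if $\fn(d)>0$, we take $\alpha<\fn(d)\wedge2$. Theorem \ref{thm_fail} $(ii)$ then shows that $(c)$ fails.
\end{proof}

\appendix

\section{Coefficients independent of $x$}\label{app}

We prove Lemma \ref{lem_known} $(ii)$ for $D=\bR^d$. Extend $\mu_t$ to all $t\in\bR$ with the same bounds. For $s<t$, let $P_{s,t}$ be the probability density with Fourier transform
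\[
\exp\Big(-c_\alpha\int_s^t\int_S|e\cdot\xi|^\alpha\mu_r(de)\,dr\Big)\leq e^{-c(t-s)|\xi|^\alpha},
\]
where $-c_\alpha|e\cdot\xi|^\alpha$ is the symbol of $L_e$. For each fixed $e$, the operator $L_e$ is bounded from $H^\alpha_p$ to $L_p$, uniformly in $e$, by the Marcinkiewicz multiplier theorem and rotation. Mollification in $x$ shows that any solution in $\cH_p(T)$ is given by Duhamel's formula
\[
u(t)=\int_0^tP_{s,t}*f(s)\,ds.
\]
So it suffices to prove that the operator with kernel
\[
K(t,s,\cdot):=1_{s<t}(-\Delta)^{\alpha/2}P_{s,t}
\]
is bounded on $L_p(\bR^{d+1})$. For $p=2$ this follows from Plancherel's theorem and Young's inequality in time.

Suppose that $t-s=1$, and write $P=P_{s,t}$. All derivatives of $P$ are bounded by constants depending only on their order and on $d,\alpha,\Lambda_0$. Also $\int|x|^{\alpha/2}P\,dx\leq N$. For any $m$ and any $\vartheta\in(0,1)$, the Gagliardo--Nirenberg inequality on a unit cube $Q$ gives
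\[
\|P\|_{W^m_1(Q)}\leq N\|P\|^{1-\vartheta}_{L_1(Q)}.
\]
Summing over the cubes by H\"older's inequality, with $\vartheta$ small, we obtain
\[
\int(1+|x|)^{\alpha/4}|D^mP|\,dx\leq N_m .
\]
By \eqref{oper}, this family of bounds is preserved by each $L_e$. Now $\partial_tK=L_tK$ and $\partial_sK=-L_sK$ for $s<t$, where $L_t$ denotes the operator at time $t$. By scaling, with $\tau=t-s>0$ and $\rho>0$,
\begin{gather*}
\int_{|x|>\rho}|K|\,dx\leq N\tau^{-3/4}\rho^{-\alpha/4},\qquad\|\nabla K\|_{L_1}\leq N\tau^{-1-1/\alpha},\\
\|\partial_tK\|_{L_1}+\|\partial_sK\|_{L_1}\leq N\tau^{-2}.
\end{gather*}
Integrate the first bound over $\tau\leq N\rho^\alpha$, and the other two over $\tau\geq\rho^\alpha$. This verifies H\"ormander's condition, in both variables, for the quasi-distance $|t-s|^{1/\alpha}+|x-y|$. The Calder\'on--Zygmund theorem gives boundedness on $L_p$ for $1<p<\infty$, with a constant depending only on $d,p,\alpha,\Lambda_0,\Lambda_1$. \qed

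\end{document}
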